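\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\mm}{\mathsf{m}}

\title{Kazhdan projections, Steinberg groups and fixed point properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

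\begin{document}

\begin{abstract}
In this paper we compare the two standard extensions of Kazhdan's property $(T)$ to Banach spaces, the spectral gap property and the fixed point property. We show that Delorme's theorem has no analogue for uniformly convex spaces, even when all of them are allowed at once. We construct a finitely presented group that has Kazhdan projections for uniformly bounded representations on every family of Banach spaces of nontrivial type, and yet acts on a Hilbert space by uniformly Lipschitz affine maps with unbounded orbits.

This group has the fixed point property for all $L_p$-spaces, $1<p<\infty$, and fails Lafforgue's strong property $(T)$ already for Hilbert spaces. The same method separates the fixed point properties for commutative and non-commutative $L_p$-spaces.
\end{abstract}

\maketitle

\section{Introduction}

Much of the usefulness of Kazhdan's property $(T)$ comes from its equivalent forms. For a countable group, a spectral gap for unitary representations is equivalent to the existence of fixed points for affine isometric actions on Hilbert spaces, by theorems of Delorme \cite{delorme} and Guichardet \cite{guichardet}. It is also equivalent to the existence of a Kazhdan projection in the maximal group $C^*$-algebra \cite{akemann-walter}.

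Each of these forms has a version for a family $\cE$ of Banach spaces. The spectral gap property $(T\cE)$ and the fixed point property $F\cE$ go back to \cite{fisher-margulis,bfgm}. Lafforgue's strong Banach property $(T^{Ban}_{\cE})$ requires Kazhdan projections for representations of small exponential growth \cite{lafforgue-duke}. Dru\c{t}u and Nowak \cite{drutu-nowak} proved that, for a uniformly convex family, a uniform spectral gap is equivalent to a Kazhdan projection for isometric representations; see also \cite{delasalle,dumas-vergara}. Together with \cite{lafforgue-jta,bfgm} this gives, for uniformly convex families with the usual closure properties,
\begin{equation}\label{eq:diagram}
(T^{Ban}_{\cE})\ \Longrightarrow\ F\cE\ \Longrightarrow\ (T\cE)\ \Longleftrightarrow\ \text{Kazhdan projection}.
\end{equation}

The main result of this paper is that the second implication cannot be reversed, even if the spectral gap is assumed for every uniformly convex family.

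\subsection*{Spectral gaps without fixed points}

For small families the failure of the converse is well known. An infinite hyperbolic group with property $(T)$ has property $(TL_p)$ for every $p\in(1,\infty)$ \cite{bfgm}, but not $FL_p$ for large $p$ \cite{bourdon-pajot,yu}. However, Delorme's argument itself changes the space, since it exponentiates an affine action to a linear one. A fair Banach version of his theorem should therefore let the space vary.

\begin{question}\label{q:delorme}
Suppose that $G$ has property $(TE)$ for every uniformly convex Banach space $E$. Does $G$ have property $FE$ for every uniformly convex Banach space $E$?
\end{question}

The standard examples suggest a positive answer. Higher rank groups and their lattices have both properties \cite{lafforgue-jta,oppenheim-sl,delaat-delasalle}; see \cite{yao} for recent progress on the strong property. The groups $\operatorname{Sp}(n,1)$ have neither, and both failures are witnessed by uniformly bounded representations on Hilbert spaces \cite{cowling,dooley,nishikawa}. To our knowledge no group separating the two properties was known, either for uniformly convex spaces or for uniformly bounded representations on Hilbert spaces. We give one group that does both.

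\begin{theorem}\label{thm:main}
There exists a finitely presented group $G$ with the following properties.
\begin{enumerate}
\item\label{main1} For every family $\cE$ of Banach spaces of nontrivial type and every $C\ge1$, the Banach algebra of $G$ defined by the representations on spaces in $\cE$ that are uniformly bounded by $C$ contains a Kazhdan projection. In particular, $G$ has property $(T\cE)$ uniformly for every uniformly convex family $\cE$.
\item\label{main2} $G$ has property $FE$ for every uniformly convex stable Banach space $E$. In particular, it has property $FL_p$ for all $1<p<\infty$.
\item\label{main3} $G$ acts on a Hilbert space by $7$-Lipschitz affine maps, and one of its elements acts as a non-zero translation.
\end{enumerate}
\end{theorem}

\subsection*{Relations between versions of property $(T)$}

Theorem \ref{thm:main} shows that the strongest hypothesis available at the right end of \eqref{eq:diagram} implies neither of the two properties at the left end, already for spaces isomorphic to Hilbert space.

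\begin{corollary}\label{cor:main}
The group $G$ fails property $FE$ for a uniformly convex space $E$ isomorphic to $\ell_2$, so the answer to Question \ref{q:delorme} is negative. Moreover, $G$ fails Lafforgue's strong property $(T)$ for Hilbert spaces.
\end{corollary}

\subsection*{Non-commutative $L_p$-spaces}

Property $(T)$ gives a spectral gap on non-commutative $L_p$-spaces, as it does on commutative ones \cite{olivier}. For fixed points the two classes behave differently.

\begin{theorem}\label{thm:nc}
For every $p\in(4,\infty)$ there exists a finitely presented group that satisfies \eqref{main1} and \eqref{main2} of Theorem \ref{thm:main}, and has an affine isometric action with unbounded orbits on the $L_p$-space of a semifinite von Neumann algebra.
\end{theorem}

\subsection*{Methods and earlier work}

The group $G$ is generated by a quotient $H$ of a Steinberg group and one more element $\xi$. The subgroup $H$ has a Kazhdan projection $P$, and we prove that the Kazhdan projection of $G$ is
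$$q=P\,\xi\,P .$$
The point is to make $q$ idempotent. One has $q^2=P\xi'\xi P$, where $\xi'$ is an independent copy of $\xi$. We impose relations that join $\xi$ to $\xi'\xi$ through the centre of a large Heisenberg group, and on a space of nontrivial type this forces $q=q^2$. In the affine action, $\xi$ and $\xi'\xi$ are translations by vectors of different lengths. This is possible because a uniformly convex norm, unlike a matrix coefficient, need not satisfy a double limit condition.

Several ingredients come from earlier work. The use of angles between finite subgroups is due to Dymara and Januszkiewicz \cite{dymara-januszkiewicz}, and to Ershov and Jaikin-Zapirain \cite{ershov-jaikin} for Steinberg groups. Its Banach version, which we follow in Proposition \ref{prop:steinberg}, is due to Oppenheim \cite{oppenheim-angles}. Deriving Banach property $(T)$ from Bourgain's Hausdorff--Young inequality is Lafforgue's idea \cite{lafforgue-jta}, and Heisenberg subgroups play a similar part in \cite{oppenheim-sl,delaat-delasalle}. The representation in Section \ref{sec:tree} is in the spirit of Pytlik and Szwarc \cite{pytlik-szwarc}. Stable spaces were introduced by Krivine and Maurey \cite{krivine-maurey}. The choice of our examples was guided by the link between stability and linear representability in \cite{byaacov}, and by the instability of non-commutative $L_p$-spaces \cite{marcolino}.

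\tableofcontents

\section{Preliminaries}

\subsection{Type and the Walsh transform}

A family $\cE$ of Banach spaces has \emph{nontrivial type} if its members have Rademacher type $p$ for a common $p>1$, with a common constant. Every uniformly convex family is of this kind. For $f:\FF^k\to E$ let
$$\widehat f(\theta)=\EE_{\varphi\in\FF^k}(-1)^{\varphi\cdot\theta}f(\varphi),\qquad \theta\in\FF^k,$$
where $\EE$ denotes the uniform average. Let $\omega_k$ be the least constant such that
$$\big(\EE_\theta\|\widehat f(\theta)\|^2\big)^{1/2}\le\omega_k\big(\EE_\varphi\|f(\varphi)\|^2\big)^{1/2}$$
for all $E\in\cE$ and all such $f$.

\begin{theorem}[Bourgain \cite{bourgain}]\label{thm:bourgain}
If $\cE$ has nontrivial type then there exist $C<\infty$ and $\rho<1$ such that $\omega_k\le C\rho^k$ for all $k$.
\end{theorem}

The statement for a family follows from the one for a single space by taking $\ell_2$-sums. For a uniformly convex family it is elementary, as $\omega_1<1$ and $\omega_{k+l}\le\omega_k\omega_l$.

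From now on $\cE$ is a family of nontrivial type. We use only that $\sum_k\omega_k<\infty$, and we set
$$\varepsilon_m=18\,\omega_{2^m}\sum_{d\ge1}\omega_d,$$
so that $\varepsilon_m\to0$. The Walsh transform is self-adjoint, hence adding to $\cE$ the duals of its members does not change $\omega_k$. We assume that this has been done.

\subsection{Representations, projections and affine actions}\label{sec:reps}

All groups are discrete. For a representation $\pi$ on $E$, let $E^\pi$ be the space of invariant vectors and $E_\pi$ the closed span of the vectors $\pi_gv-v$. Given a family $\cF$ of representations of $G$, the algebra $C_\cF(G)$ is the completion of the group algebra for the norm $\sup_{\pi\in\cF}\|\pi(f)\|$. A \emph{Kazhdan projection} is a central idempotent of $C_\cF(G)$ that acts in every $\pi\in\cF$ as a projection onto $E^\pi$ along $E_\pi$.

Suppose that a Kazhdan projection lies within distance $1/2$ of a finitely supported probability measure $\mu$. Then $\|\pi(\mu)|_{E_\pi}\|\le1/2$, and therefore
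$$\max_{g\in\operatorname{supp}\mu}\|\pi_gv-v\|\ge\|v\|/2\qquad(\pi\in\cF,\ v\in E_\pi).$$
Thus $\cF$ has a spectral gap. The group has \emph{property $(T\cE)$ uniformly} if the family of all its isometric representations on spaces in $\cE$ has a spectral gap. It has \emph{property $FE$} if all its affine isometric actions on $E$ have fixed points.

A representation bounded by $C$ is isometric for the norm $\sup_g\|\pi_gv\|$, which is $C$-equivalent to the original one. This renorming preserves nontrivial type of a family, and it preserves uniform convexity \cite[Proposition 2.3]{bfgm}.

If a finite group $F$ acts on $E$ by affine isometries, we write
$$A_Fv=\frac1{|F|}\sum_{g\in F}gv.$$
This Markov operator is a $1$-Lipschitz affine retraction onto the fixed points of $F$.

A Banach space is \emph{stable} if $\lim_i\lim_j\|v_i-w_j\|=\lim_j\lim_i\|v_i-w_j\|$ for all bounded sequences for which both iterated limits exist. The spaces $L_p$, $1\le p<\infty$, are stable \cite{krivine-maurey}.

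\subsection{Steinberg groups}\label{sec:st}

Let $L$ be the \emph{Leavitt algebra}, the unital $\FF$-algebra with generators $s_0,s_1,t_0,t_1$ and relations
$$t_is_j=\delta_{ij},\qquad s_0t_0+s_1t_1=1.$$
For a binary word $\sigma=\sigma_1\cdots\sigma_m$ put $s_\sigma=s_{\sigma_1}\cdots s_{\sigma_m}$ and $t_\sigma=t_{\sigma_m}\cdots t_{\sigma_1}$. Then $t_\sigma s_\sigma=1$, and $t_\sigma s_\tau=0$ if neither word is a prefix of the other. The elements $s_\sigma t_\tau$ with $|\sigma|=|\tau|=m$ are matrix units spanning a unital subalgebra $M_m$, isomorphic to the algebra of $2^m\times2^m$ matrices over $\FF$.

Throughout, $R$ is a finitely generated $\FF$-algebra containing $L$ as a unital subalgebra. The \emph{Steinberg group} $\St_4(R)$ has generators $x_{ij}(r)$, for $1\le i\ne j\le4$ and $r\in R$, and relations
\begin{align*}
x_{ij}(r)x_{ij}(r')&=x_{ij}(r+r'),\\
[x_{ij}(r),x_{jl}(r')]&=x_{il}(rr')&&(i\ne l),\\
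[x_{ij}(r),x_{kl}(r')]&=1&&(j\ne k,\ i\ne l).
\end{align*}
It is perfect, each $x_{ij}(r)$ has square $1$, and it maps onto the group of elementary matrices. If $R$ is finitely presented then so is $\St_4(R)$, by a theorem of Krsti\'c and McCool \cite{krstic-mccool}.

For a subspace $U\subseteq R$ put $X_{ij}(U)=\{x_{ij}(u):u\in U\}$ and $X_{ij}=X_{ij}(R)$. If $U$ contains $1$ and generates $R$, then
$$X_{12}(U),\quad X_{23}(U),\quad X_{34}(U),\quad X_{41}(U)$$
generate $\St_4(R)$. Indeed, commutators produce all the $X_{ij}(U)$, and the elements $r$ such that all $x_{ij}(r)$ lie in a given subgroup form a subring.

We also need the subgroups
$$K_j(R)=\langle X_{kl}:l\ne j\rangle,\qquad K^i(R)=\langle X_{kl}:k\ne i\rangle .$$
The first fixes the $j$-th standard column vector, and the second fixes the $i$-th standard row vector. Both are finitely generated. For $K_j(R)$, the subring argument applies to the three indices other than $j$, and then $x_{jl}(r)=[x_{jk}(1),x_{kl}(r)]$. The case of $K^i(R)$ is symmetric.

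\section{Markov operators on Steinberg groups}

In this section we approximate the Kazhdan projection of $\St_4(R)$ by a product of four Markov operators of finite subgroups. All spaces belong to $\cE$.

\subsection{Groups generated by a bilinear map}

\begin{lemma}\label{lem:tensor}
Let $U,W,Z$ be finite $\FF$-vector spaces, and let $\zeta:U\times W\to Z$ be a bilinear map whose values span $Z$. For $u\in U$ let $Z_u=\zeta(u,W)$. For every isometric representation of $Z$ on $E$ and every $v\in E$,
$$\|v-A_Zv\|\le3\Big(\sum_{d\ge1}\omega_d\Big)\max_{u\in U}\|v-A_{Z_u}v\|.$$
\end{lemma}

\begin{proof}
Let $\delta$ denote the maximum. For a subspace $S\subseteq U$ let $Z_S$ be the span of $\zeta(S,W)$. Suppose that $\dim S=d\ge1$, and consider the function $f(u)=A_{Z_u}v-v$ on $S\simeq\FF^d$. At least half of the linear forms on $S$ are non-zero, so one of these, $\theta$, satisfies $\|\widehat f(\theta)\|\le\sqrt2\,\omega_d\delta$.

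Let $S'=\ker\theta$. The product $A_{Z_{S'}}A_{Z_u}$ equals $A_{Z_{S'}}$ if $\theta(u)=0$, and $A_{Z_S}$ otherwise. Hence
$$A_{Z_{S'}}\widehat f(\theta)=\tfrac12\big(A_{Z_{S'}}v-A_{Z_S}v\big),$$
and $\|A_{Z_{S'}}v-A_{Z_S}v\|\le3\omega_d\delta$. We descend in this way from $S=U$ to $S=0$ and add the estimates.
\end{proof}

\subsection{Heisenberg groups}

\begin{lemma}\label{lem:heis}
Let $U\subseteq R$ be a finite-dimensional subspace with $M_mUM_m\subseteq U$, and let $i,j,l$ be distinct. The groups $X=X_{ij}(U)$ and $Y=X_{jl}(U)$ generate a finite group $N$, and in every isometric representation of $N$ on $E$,
$$\|A_XA_Y-A_N\|\le\varepsilon_m,\qquad\|A_YA_X-A_N\|\le\varepsilon_m .$$
\end{lemma}

\begin{proof}
Write $x=x_{ij}$, $y=x_{jl}$ and $\zeta(u,w)=x_{il}(uw)$, so that
$$y(w)x(u)=x(u)y(w)\zeta(u,w).$$
The elements $\zeta(u,w)$, for $u,w\in U$, generate a finite central subgroup $Z$ of $N$. We have $N=XYZ$ and $A_N=A_ZA_XA_Y$.

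Let $k=2^m$, and denote the matrix units of $M_m$ by $\mm_{ab}$, $1\le a,b\le k$. Put $U'=U\mm_{11}$ and $W'=\mm_{11}U$. Since $uw=\sum_a(u\mm_{a1})(\mm_{1a}w)$, the set $\zeta(U',W')$ generates $Z$.

Fix $u\in U'$ and let $Z_u=\zeta(u,W')$. Given $v_0\in E$, let $v=(1-A_{Z_u})A_Yv_0$. This vector is fixed by $Y$, is annihilated by $A_{Z_u}$, and has norm at most $2\|v_0\|$. For $\varphi,\theta\in\FF^k$ put
$$f(\varphi)=x\Big(u\sum_a\varphi_a\mm_{1a}\Big)v,\qquad Y_\theta=\Big\{y\Big(\sum_a\theta_a\mm_{a1}w\Big):w\in W'\Big\}.$$
By the commutation relation, the element of $Y_\theta$ with parameter $w$ acts on $f(\varphi)$ as $\zeta(u,w)^{\varphi\cdot\theta}$. Hence $A_{Y_\theta}f(\varphi)$ equals $f(\varphi)$ if $\varphi\cdot\theta=0$, and $0$ otherwise. It follows that
$$(2A_{Y_\theta}-1)\widehat f(0)=\widehat f(\theta).$$
The operator $2A_{Y_\theta}-1$ is an involution of norm at most $3$. So $\|\widehat f(0)\|\le3\|\widehat f(\theta)\|$ for every $\theta$, and consequently $\|\widehat f(0)\|\le3\omega_k\|v\|$.

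As $A_Xv=A_X\widehat f(0)$ and $Z_u$ is central, we obtain
$$\|(1-A_{Z_u})A_XA_Yv_0\|\le6\omega_k\|v_0\|\qquad\text{for all }u\in U'.$$
Lemma \ref{lem:tensor}, applied to the vector $A_XA_Yv_0$, gives the first inequality. The second is the adjoint of the first one for the contragredient representation.
\end{proof}

\subsection{From Heisenberg groups to projections}\label{sec:proj}

Fix a finite generating set $U_0$ of $R$ containing $1$, and let $U_m$ be the span of $M_mU_0M_m$. We write $A_{ij}=A_{X_{ij}(U_m)}$, leaving out $m$ from the notation, and we set
$$B_m=A_{12}A_{23}A_{34},\qquad T_m=B_mA_{41}.$$

\begin{proposition}\label{prop:steinberg}
Every affine isometric action of $\St_4(R)$ on $E\in\cE$ has a fixed point. For every isometric representation $\pi$ of $\St_4(R)$ on $E$ there exists a projection $P$ onto $E^\pi$ along $E_\pi$, and
$$\|T_m-P\|\le2000\,\varepsilon_m\qquad\text{whenever }\varepsilon_m\le1/224.$$
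\end{proposition}

\begin{proof}
Fix $m$ with $\varepsilon=\varepsilon_m\le1/224$, and consider an affine isometric action. Denote the four operators $A_{12},A_{23},A_{34},A_{41}$, taken in any order, by $A_1,\dots,A_4$. Put
$$d_i(v)=\|v-A_iv\|,\qquad\delta(v)=\max_id_i(v).$$

Any two of the four subgroups either commute or are as in Lemma \ref{lem:heis}. Let $N$ be the finite group generated by the $i$-th and the $j$-th subgroups, and let $o=A_Nv$. Taking $o$ as the origin, we get $\|A_iA_jv-o\|\le\varepsilon\|v-o\|$. Since $\|v-A_iA_jv\|\le2\delta(v)$, this gives $\|v-o\|\le4\delta(v)$, and then
$$\|A_iA_jv-A_jA_iv\|\le8\varepsilon\delta(v).$$
Therefore
$$d_i(A_jv)\le d_i(v)+8\varepsilon\delta(v),\qquad d_j(A_jv)=0,$$
and in particular $\delta(A_jv)\le2\delta(v)$. For $T=A_1A_2A_3A_4$ we deduce
$$\delta(Tv)\le8\varepsilon(2+4+8)\delta(v)=112\,\varepsilon\delta(v)\le\delta(v)/2.$$
We also have $\|Tv-v\|\le4\delta(v)$. So $T^nv$ converges to a point $Pv$ with $\delta(Pv)=0$, that is, to a fixed point of $\St_4(R)$, and
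$$\|Tv-Pv\|\le8\delta(Tv)\le896\,\varepsilon\delta(v).$$

If the action is linear then $\delta(v)\le2\|v\|$. Hence $T^n\to P$ in norm, $P$ is a projection onto $E^\pi$, and $\|T-P\|\le2000\,\varepsilon$. The same argument for the contragredient representation shows that $P^*$ takes values in the invariant functionals, so $P\pi_g=P$ for all $g$. Since $v-Pv\in E_\pi$ for every $v$, the kernel of $P$ is $E_\pi$. In particular, $P$ does not depend on $m$.
\end{proof}

\section{Kazhdan projections from doubling relations}

\subsection{Doubling structures}

Let
$$c=x_{31}(1)x_{13}(1)\in\St_4(R),\qquad z=x_{31}(1)\in\St_4(L).$$
When a homomorphism $\St_4(R)\to G$ is given, we use the same notation for elements and subgroups of $\St_4(R)$ and for their images.

\begin{definition}\label{def:doubling}
A \emph{doubling structure} on a group $G$ consists of a homomorphism $\St_4(R)\to G$ with image $H$, a homomorphism $\kappa:\St_4(L)\to G$, and an element $\xi\in G$, such that the following hold for $\xi'=c\xi c^{-1}$.
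\begin{itemize}
\item[(D1)] $G$ is generated by $H$ and $\xi$.
\item[(D2)] $\xi$ commutes with $K_3(R)$, and $\xi'$ commutes with $K_1(R)$ and with $\xi$.
\item[(D3)] $\kappa(K_1(L))\subseteq H$ and $\kappa(K^3(L))\subseteq\xi H\xi^{-1}$.
\item[(D4)] $\kappa(z)\,\xi\in H\,\xi'\xi\,H$.
\end{itemize}
\end{definition}

One should think of $\xi$ as living on the third coordinate, and of $\xi'$ as a copy of it on the first.

\begin{theorem}\label{thm:projection}
Let $G$ be a group with a doubling structure, and let $\cF$ be a family of isometric representations of $G$ on spaces in $\cE$. The finitely supported probability measures $T_m\xi T_m$ converge in $C_\cF(G)$ to a Kazhdan projection.
\end{theorem}

The proof occupies the next two subsections. We fix an isometric representation of $G$ on $E\in\cE$, and write $gv$ for $\pi_gv$. We denote by $P$ the projection onto the space $E^H$ of $H$-fixed vectors given by Proposition \ref{prop:steinberg}, and we put $q=P\xi P$.

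\subsection{From the relations to an idempotent}

\begin{lemma}\label{lem:product}
If $\eta\in G$ commutes with $X_{41}$ and $w\in E^H$, then
$$\lim_{m\to\infty}B_m\eta w=P\eta w,\qquad P\xi'\eta w=qP\eta w .$$
\end{lemma}

\begin{proof}
The vector $\eta w$ is fixed by $X_{41}$, so $B_m\eta w=T_m\eta w\to P\eta w$. By (D2), $\xi'$ commutes with $B_m$. Hence
$$P\xi'\eta w=PB_m\xi'\eta w=P\xi'B_m\eta w\longrightarrow P\xi'P\eta w .$$
Finally $P\xi'P=q$, because $c\in H$.
\end{proof}

\begin{lemma}\label{lem:idempotent}
$q^2=q$.
\end{lemma}

\begin{proof}
As $X_{41}\subseteq K_3(R)$, Lemma \ref{lem:product} and (D4) give
$$q^2=P\xi'\xi P=P\kappa(z)\xi P.$$
Let $X=\kappa(X_{32}(M_m))$ and $Y=\kappa(X_{21}(M_m))$, and let $N$ be the group they generate. The element $\kappa(z)$ lies in the centre of $N$. By (D3) we have $P=PA_X$ and $\xi P=A_Y\xi P$. Since $(1-\kappa(z))A_N=0$,
$$q-q^2=P(1-\kappa(z))\xi P=P(1-\kappa(z))(A_XA_Y-A_N)\xi P .$$
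By Lemma \ref{lem:heis} the right hand side has norm at most $2\varepsilon_m$, for every $m$.
\end{proof}

\subsection{From the idempotent to a Kazhdan projection}

\begin{lemma}\label{lem:invariant}
If $w\in E^H$ and $P\xi w=w$, then $w$ is fixed by $G$. The same holds if $P\xi^{-1}w=w$.
\end{lemma}

For strictly convex $E$ this is immediate. In general we need many commuting copies of $\xi$.

\begin{proof}
We use only (D1) and (D2), which also hold for $\xi^{-1}$, so it suffices to prove the first statement. Fix $d\ge1$, and identify $\FF^d$ with the set of binary words of length $d$. For $\sigma\in\FF^d$ put
$$g_\sigma=x_{32}(t_\sigma)x_{23}(s_\sigma),\qquad h_\sigma=x_{21}(s_\sigma)x_{12}(t_\sigma),\qquad\xi_\sigma=g_\sigma\xi g_\sigma^{-1}.$$
We check four facts.

(a) \emph{$h_\sigma\xi_\sigma h_\sigma^{-1}=\xi'$.} Write $s=s_\sigma$, $t=t_\sigma$ and $K=K_3(R)$. Using $ts=1$ and moving elements of $K$ to the right, we find
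\begin{align*}
h_\sigma g_\sigma K&=x_{21}(s)\,x_{32}(t)x_{13}(1)x_{23}(s)K\\
&=x_{31}(1)x_{32}(t)\,x_{21}(s)x_{13}(1)x_{23}(s)K\\
&=x_{31}(1)x_{32}(t)x_{13}(1)K=cK.
\end{align*}
The claim follows, since $K$ commutes with $\xi$.

(b) \emph{$h_\sigma$ commutes with $\xi_\tau$ for $\tau\ne\sigma$.} Indeed, $h_\sigma$ commutes with $g_\tau$ because $t_\sigma s_\tau=t_\tau s_\sigma=0$, and it lies in $K$.

(c) \emph{$\xi_\sigma$ commutes with $X_{41}$.} Indeed, both $g_\sigma$ and $\xi$ do.

(d) \emph{The elements $\xi_\sigma$ commute with each other.} Indeed, $\xi'$ commutes with $\xi$ and with $g_\tau\in K_1(R)$, hence with $\xi_\tau$. Now conjugate by $h_\sigma^{-1}$ and use (a) and (b).

Next, $P\eta w=w$ for every product $\eta$ of distinct elements $\xi_\sigma$. This follows by induction on the number of factors: if $\eta=\xi_\sigma\eta'$ then (a)--(c) and Lemma \ref{lem:product} give
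$$P\eta w=Ph_\sigma\eta w=P\xi'\eta'w=qP\eta'w=qw=w.$$

Define $f:\FF^d\to E$ by
$$f(\theta)=\Big(\prod_{\sigma\,:\,\sigma\cdot\theta=1}\xi_\sigma\Big)w.$$
Fix $\sigma\ne0$. By (a), (b) and (d) we have $h_\sigma f(\theta)=(\xi')^{\sigma\cdot\theta}\eta w$, where $\eta$ is a product of distinct elements $\xi_\tau$ depending on $\theta$. By (c) and Lemma \ref{lem:product},
$$B_mh_\sigma f(\theta)=(\xi')^{\sigma\cdot\theta}B_m\eta w\longrightarrow(\xi')^{\sigma\cdot\theta}w.$$
Hence $B_mh_\sigma\widehat f(\sigma)\to\frac12(w-\xi'w)$, and so $\|w-\xi'w\|\le2\|\widehat f(\sigma)\|$ for every $\sigma\ne0$. It follows that
$$\|w-\xi'w\|\le2\sqrt2\,\omega_d\|w\|.$$
Letting $d\to\infty$ we get $\xi'w=w$. The subgroup $H$ and the element $\xi'$ generate $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:projection}]
By Proposition \ref{prop:steinberg}, $T_m\xi T_m\to q$ in norm, uniformly over $\cF$. The operator $q$ is the identity on $E^\pi$. By Lemmas \ref{lem:idempotent} and \ref{lem:invariant}, its range consists of $G$-fixed vectors.

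The adjoint $q^*$ is the operator $P\xi^{-1}P$ of the contragredient representation, and it is idempotent. By Lemma \ref{lem:invariant} its range consists of invariant functionals. Thus $\pi_gq=q\pi_g=q$ for every $g\in G$.

Since $q$ is a limit of probability measures, $v-qv\in E_\pi$ for all $v$. So $q$ is the projection onto $E^\pi$ along $E_\pi$. This holds in every $\pi\in\cF$, hence the limit in $C_\cF(G)$ is a central idempotent and a Kazhdan projection.
\end{proof}

\subsection{Fixed points in stable spaces}

When the norm is stable, the same relations also give fixed points.

\begin{theorem}\label{thm:stable}
A group $G$ with a doubling structure has property $FE$ for every uniformly convex stable Banach space $E$.
\end{theorem}

\begin{proof}
Consider an affine isometric action of $G$ on $E$. By Proposition \ref{prop:steinberg} we may assume that $H$ fixes $0$, so that $H$ acts linearly. We first show that
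\begin{equation}\label{eq:stable}
\|\xi'\xi v-w\|=\|\xi v-w\|\qquad\text{for all }v,w\in E^H.
\end{equation}
Let $\sigma_i$ be the word $1^i0$, and put
$$x_i=\kappa\big(x_{32}(t_{\sigma_i})\big),\qquad y_j=\kappa\big(x_{21}(s_{\sigma_1}+\dots+s_{\sigma_j})\big).$$
These elements have square $1$. By (D3), $x_i$ fixes $w$ and $y_j$ fixes $\xi v$. Hence
$$\|x_i\xi v-y_jw\|=\|x_iy_jx_iy_j\,\xi v-w\|.$$
The commutator $x_iy_jx_iy_j$ equals $\kappa(z)$ if $i\le j$, and $1$ if $i>j$. In particular, the sequences $x_i\xi v$ and $y_jw$ are bounded. Stability gives $\|\kappa(z)\xi v-w\|=\|\xi v-w\|$, and \eqref{eq:stable} follows from (D4).

Let $r=\inf\{\|\xi v-w\|:v,w\in E^H\}$. We claim that $r=0$. Given $v,w\in E^H$, put $v_1=P\xi v$ and
$$D=\xi v-(\xi')^{-1}w,\qquad D_1=v_1-(\xi')^{-1}w.$$
By \eqref{eq:stable}, $\|D\|=\|\xi v-w\|$. We also have $\|D_1\|=\|\xi v_1-w\|\ge r$ and $\|D-D_1\|=\|\xi v-v_1\|\ge r$. By (D2), $B_mD_1=D_1$ and $B_m\xi v=T_m\xi v$, so that $B_mD\to D_1$. As $B_m$ is a contraction,
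$$r\le\|D_1\|\le\Big\|\frac{D+D_1}2\Big\|\le\|D\|.$$
If $r>0$, choosing $v,w$ with $\|D\|$ close to $r$ contradicts uniform convexity. This proves the claim.

By \eqref{eq:stable} we have $\|\xi'w-w\|\le2\|\xi v-w\|$. So there exist $w_n\in E^H$ with $\xi'w_n-w_n\to0$, and therefore $gw_n-w_n\to0$ for every $g\in G$.

Write the action as $gv=\pi_gv+b(g)$, so that $w_n-\pi_gw_n\to b(g)$. By Theorem \ref{thm:projection} there is a projection $\cP_\pi$ onto $E^\pi$ along $E_\pi$, and a finitely supported probability measure $\mu$ with $\|\pi(\mu)|_{E_\pi}\|\le1/2$. Put $w_n'=w_n-\cP_\pi w_n\in E_\pi$. The sequence $(1-\pi(\mu))w_n'=(1-\pi(\mu))w_n$ converges, and $1-\pi(\mu)$ is invertible on $E_\pi$. So $w_n'$ converges. Its limit $w'$ satisfies $w'-\pi_gw'=b(g)$ for all $g$, and is a fixed point.
\end{proof}

\section{Affine actions without fixed points}

We now realize doubling structures in groups of affine maps. The construction starts from the following data.

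\begin{definition}\label{def:seed}
A \emph{seed} with ratio $\lambda\in(0,1)$ consists of a uniformly bounded representation of a countable group $\Lambda$ on a Banach space $X_0$, a homomorphism $\St_4(L)\to\Lambda$, and vectors $\alpha,\beta\in X_0$, such that $\alpha$ is fixed by $K_1(L)$, $\beta$ is fixed by $K^3(L)$, and
$$\alpha+\beta\ne0,\qquad\lambda(\alpha+z\beta)\in\Lambda(\alpha+\beta).$$
\end{definition}

The group $\St_4(L)$ acts on column vectors $v\in L^4$ and on row vectors $f\in L^4$, preserving the product $fv\in L$. Let $\mathbf v$ be the first standard column vector and $\mathbf f$ the third standard row vector. They are fixed by $K_1(L)$ and $K^3(L)$ respectively, and
$$\mathbf f\,\mathbf v=0,\qquad(\mathbf fz^{-1})\,\mathbf v=1.$$

\subsection{A uniformly bounded representation}\label{sec:tree}

\begin{proposition}\label{prop:tree}
There exists a seed with ratio $2/3$ in which $X_0$ is a Hilbert space and the representation is bounded by $7$.
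\end{proposition}

\begin{proof}
Let $\Pi$ be the real Hilbert space with an orthonormal basis consisting of vectors $\alpha_v$ and $\beta_f$, indexed by the columns and the rows. The group $\St_4(L)$ permutes this basis and preserves the set
$$\Theta=\{\alpha_v+\beta_f:fv=0\}\cup\{\tfrac23(\alpha_v+\beta_f):fv=1\}.$$
Two distinct elements of $\Theta$ involve at most one common basis vector. Hence
\begin{equation}\label{eq:theta}
\tfrac89\le\|\theta\|^2\le2,\qquad|\langle\theta,\theta'\rangle|\le\tfrac34\|\theta\|^2\qquad(\theta\ne\theta'\in\Theta).
\end{equation}
We build a representation in which the whole of $\Theta$ becomes part of a single orbit.

Let $W$ be the free product of copies of $\ZZ/2\ZZ$ indexed by $\Theta$. Its Cayley graph is a tree in which each vertex meets exactly one edge of each colour $\theta\in\Theta$. Call a vertex even or odd according to its word length. Let $\Lambda=W_{\rm even}\rtimes\St_4(L)$, where $\St_4(L)$ permutes the free factors. This group acts on the tree, preserves parity, and is transitive on the odd vertices. The subgroup $\St_4(L)$ fixes the even vertex $1$.

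Consider the functions $\phi$ that assign a real number to each odd vertex and a vector of $\Pi$ to each even vertex, and that satisfy
$$\langle\phi(p),\theta\rangle=\phi(o)$$
whenever an even vertex $p$ is joined to an odd vertex $o$ by an edge of colour $\theta$. The group $\Lambda$ acts on these functions by
$$(g\phi)(go)=\phi(o),\qquad(g\phi)(gp)=\bar g\phi(p),$$
where $\bar g$ is the image of $g$ in $\St_4(L)$.

For an odd vertex $o$, let $\theta(p,o)$ be the colour of the first edge on the path from $p$ to $o$. Let $Q_\theta$ be the orthogonal projection onto $\theta^\perp$, and define
$$N_o(\phi)^2=\phi(o)^2+\sum_{p\ \rm even}\|Q_{\theta(p,o)}\phi(p)\|^2 .$$
The number $\phi(o)$ and the vectors $Q_{\theta(p,o)}\phi(p)$ can be prescribed freely, and they determine $\phi$, as one sees by moving away from $o$. So $Y=\{\phi:N_o(\phi)<\infty\}$ is a Hilbert space. Moreover, $N_{go}(g\phi)=N_o(\phi)$ for $g\in\Lambda$.

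We claim that $N_{o'}\le7N_o$ for all odd vertices $o,o'$. Let
$$o=o_0,\ p_1,\ o_1,\ \dots,\ p_n,\ o_n=o'$$
be the path joining them. Put $\theta_i=\theta(p_i,o)$ and $r_i=\|Q_{\theta_i}\phi(p_i)\|$. We have
$$\phi(p_i)=Q_{\theta_i}\phi(p_i)+\phi(o_{i-1})\,\theta_i/\|\theta_i\|^2 .$$
Taking the scalar product with the colour of the edge from $p_i$ to $o_i$, and using \eqref{eq:theta}, we obtain
$$|\phi(o_i)|\le\sqrt2\,r_i+\tfrac34|\phi(o_{i-1})|.$$
By Young's convolution inequality,
$$\sum_{i=0}^n\phi(o_i)^2\le16\Big(\phi(o)^2+2\sum_{i=1}^n r_i^2\Big)\le32\,N_o(\phi)^2 .$$
The even vertices off the path contribute the same terms to $N_o$ and to $N_{o'}$, while $\|\phi(p_i)\|^2\le r_i^2+\frac98\phi(o_{i-1})^2$. Hence
$$N_{o'}(\phi)^2\le N_o(\phi)^2+\tfrac98\sum_{i=0}^n\phi(o_i)^2\le37\,N_o(\phi)^2,$$
which proves the claim.

Thus $\Lambda$ acts on $Y$, and on $X_0=Y^*$, by operators of norm at most $7$. The formula $j(y)(\phi)=\langle\phi(1),y\rangle$ defines a linear $\St_4(L)$-equivariant map $j:\Pi\to X_0$. For $\theta\in\Theta$, the functional $j(\theta)$ is the evaluation at an odd vertex. These evaluations are non-zero and form a single $\Lambda$-orbit. Therefore $\alpha=j(\alpha_{\mathbf v})$ and $\beta=j(\beta_{\mathbf f})$ have the required properties.
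\end{proof}

\subsection{From a seed to an affine action}

\begin{proposition}\label{prop:induce}
Consider a seed with ratio $\lambda$ whose representation is bounded by $C$, and let $p\ge1$ satisfy $2\lambda^p<1$. There exists a group $G_0$ of $C$-Lipschitz affine maps of a countable $\ell_p$-sum $X$ of copies of $X_0$, with a doubling structure over a finitely presented algebra $R$, in which $\xi$ is a non-zero translation.
\end{proposition}

\begin{proof}
\emph{The space.} Let $V$ be the free right $\FF[\Lambda]$-module with basis $(e_\sigma)$, indexed by all finite binary words. Split the basis into two infinite parts, and let $s_0,s_1$ map the basis bijectively onto these parts. Let $t_i$ invert $s_i$ on the $i$-th part and vanish on the other one. This embeds $L$ into $\End(V)$. We write $e_\sigma^{(i)}$ for the copy of $e_\sigma$ in the $i$-th summand of $V^4$.

Let $\Omega$ be the set of vectors of $V^4$ with trivial stabilizer in $\Lambda$. It contains the vectors $e_\sigma^{(i)}$ and is invariant under all module automorphisms of $V^4$. Fix a transversal $\Omega_0$ for the action of $\Lambda$ on $\Omega$. Let $X$ be the space of maps $F:\Omega\to X_0$ such that $F(vg)=g^{-1}F(v)$ for $g\in\Lambda$, and
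$$\|F\|^p=\sum_{v\in\Omega_0}\|F(v)\|^p<\infty.$$
The automorphisms of $V^4$ act on $X$ by $(hF)(v)=F(h^{-1}v)$, with norms at most $C$.

Denote by $[v,y]$ the element of $X$ that is supported on $v\Lambda$ and takes the value $y$ at $v$. Then $h[v,y]=[hv,y]$ and $[vg,y]=[v,gy]$. For a $p$-summable family $y=(y_\sigma)$ in $X_0$ we put
$$[y]=\sum_\sigma[e_\sigma^{(3)},y_\sigma].$$

\emph{The vectors.} Let $x=\alpha+\beta$. Call a word \emph{special} if it does not contain the letter $1$. For $g\in\St_4(L)$, let $\hat g$ be the automorphism of $V$ that fixes $e_\sigma$ if $\sigma$ is special, and sends it to $e_\sigma g$ otherwise. Then $\iota(g)=\diag(1,1,\hat g,1)$ is a homomorphism. Define
$$(a_\sigma,b_\sigma)=\begin{cases}(0,\ \lambda^{|\sigma|}x)&\text{if $\sigma$ is special},\\ (\lambda^{|\sigma|}\alpha,\ \lambda^{|\sigma|}\beta)&\text{otherwise}.\end{cases}$$
These families are $p$-summable because $2\lambda^p<1$. The vector $[a]$ is fixed by $\iota(K_1(L))$, the vector $[b]$ is fixed by $\iota(K^3(L))$, and $a_\sigma+b_\sigma=\lambda^{|\sigma|}x$ for all $\sigma$.

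Write $[a]+\iota(z)[b]=[y]$. Then $y_\sigma=\lambda^{|\sigma|}x$ if $\sigma$ is special, and $y_\sigma\in\lambda^{|\sigma|-1}\Lambda x$ otherwise. So each exponent $k\ge0$ of $\lambda$ occurs for exactly
$$1+(2^{k+1}-1)=2^{k+1}$$
words.

On the other hand, $c$ sends $e_\sigma^{(3)}$ to $e_\sigma^{(1)}$, and the elementary product
$$h_0=x_{23}(1)x_{32}(1)\cdot x_{32}(t_1)x_{23}(s_1)\cdot x_{12}(t_0)x_{21}(s_0)$$
sends $e_\sigma^{(1)}$ to $(s_0e_\sigma)^{(3)}$ and $e_\sigma^{(3)}$ to $(s_1e_\sigma)^{(3)}$. Hence
$$h_0\big([a+b]+c[a+b]\big)=[y'],$$
where $y'$ takes each value $\lambda^kx$, $k\ge0$, exactly $2^{k+1}$ times, and takes no other value.

The multiplicities agree. So there is an automorphism $u$ of $V$, of the form $e_\sigma\mapsto e_{\sigma'}g_\sigma$ with $\sigma\mapsto\sigma'$ a bijection and $g_\sigma\in\Lambda$, such that $h=\diag(1,1,u,u^{-1})\,h_0$ satisfies
\begin{equation}\label{eq:double}
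h\big([a+b]+c[a+b]\big)=[a]+\iota(z)[b].
\end{equation}

\emph{The group.} Let $R$ be obtained from $L$ by freely adjoining finitely many variables. Map it to $\End(V)$ so that the variables go to $u^{\pm1}$ and to the automorphisms $\hat g^{\pm1}$, for $g$ in a finite generating set of $\St_4(L)$. Let $H$ be the image of $\St_4(R)$ in the group of invertible operators on $X$.

By Whitehead's lemma, a diagonal matrix with two mutually inverse unit entries, and all other entries $1$, is a product of elementary matrices. So is a diagonal matrix whose only entry different from $1$ is a product of commutators of units. Hence $h\in H$. Since $\St_4(L)$ is perfect, the image of $\iota$ also lies in $H$.

Write $\tau_F$ for the translation by $F\in X$, and put
$$\xi=\tau_{[a+b]},\qquad G_0=\langle H,\xi\rangle,\qquad\kappa(g)=\tau_{[a]}\,\iota(g)\,\tau_{[a]}^{-1}.$$
The linear parts of the elements of $G_0$ lie in $H$, so these elements are $C$-Lipschitz. Condition (D1) holds by definition. Condition (D2) holds because $K_j(R)$ fixes the $j$-th summand of $V^4$ pointwise, and translations commute.

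For $g\in K_1(L)$ we have $\kappa(g)=\iota(g)$, and for $g\in K^3(L)$ we have $\kappa(g)=\xi\iota(g)\xi^{-1}$. This is (D3). These two subgroups generate $\St_4(L)$, as they contain every $X_{kl}$ except $X_{31}=[X_{32},X_{21}]$. So $\kappa$ does take values in $G_0$. Finally, by \eqref{eq:double},
$$\kappa(z)\xi=\tau_{[a]+\iota(z)[b]}\,\iota(z)=h\,\xi'\xi\,h^{-1}\iota(z),$$
which is (D4).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{lemma}\label{lem:fp}
Every group $G_0$ with a doubling structure over a finitely presented algebra $R$ is a quotient of a finitely presented group $G$ with a doubling structure, by a map sending $\xi$ to $\xi$.
\end{lemma}

\begin{proof}
The group $\St_4(R)*\St_4(L)*\langle\xi\rangle$ is finitely presented and maps onto $G_0$. The subgroups in (D2) and (D3) are finitely generated, by Section \ref{sec:st}. Hence (D2)--(D4) follow from finitely many relations that hold in $G_0$: commutation relations with generators, and one relation witnessing each of the finitely many required memberships.

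Let $G$ be the quotient by these relations. It satisfies (D1) as well, by (D3) and because $K_1(L)$ and $K^3(L)$ generate $\St_4(L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:induce} with $p=2$ to the seed of Proposition \ref{prop:tree}. This is possible because $2\cdot(2/3)^2<1$, and the resulting space $X$ is a Hilbert space. Let $G$ be the finitely presented group given by Lemma \ref{lem:fp}.

Its action on $X$ proves \eqref{main3}. Statement \eqref{main1} follows from Theorem \ref{thm:projection} and the renorming in Section \ref{sec:reps}. Statement \eqref{main2} is Theorem \ref{thm:stable}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Write the action on $X$ as $gv=\pi_gv+b(g)$. It is isometric for the equivalent uniformly convex norm $\sup_g\|\pi_gv\|$, and it has no fixed point. This proves the first statement.

For the second we use the argument of \cite{lafforgue-jta}. The representation $(v,t)\mapsto(\pi_gv+tb(g),t)$ on $X\oplus\RR$ grows at most linearly in the word length. So for every $s>0$ it is bounded by a multiple of $e^{s|g|}$, and strong property $(T)$ would give a Kazhdan projection for it, or for its complexification. The functional $t$ is invariant, so the projection of $(0,1)$ would be an invariant vector with $t=1$. Such a vector is a fixed point of the affine action, which is impossible.
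\end{proof}

\subsection{Non-commutative $L_p$-spaces}

\begin{proof}[Proof of Theorem \ref{thm:nc}]
An $\ell_p$-sum of non-commutative $L_p$-spaces is again such a space. As in the proof of Theorem \ref{thm:main}, it therefore suffices to find an isometric seed with $X_0=L_p(\mathcal M)$ and $2\lambda^p<1$.

Consider self-adjoint unitaries $\alpha_v$ and $\beta_f$, indexed by columns and rows, with the following relations. The $\alpha_v$ commute with each other, and so do the $\beta_f$. The unitaries $\alpha_v$ and $\beta_f$ commute if $fv=1$ and anticommute otherwise. Let $\mathcal N$ be the corresponding twisted group von Neumann algebra of $\bigoplus\ZZ/2\ZZ$, with its canonical trace. The group $\St_4(L)$ acts on $\mathcal N$ by trace-preserving automorphisms, permuting the generators.

Put $\alpha_0=\alpha_{\mathbf v}$ and $\beta_0=\beta_{\mathbf f}$. They anticommute, so $\alpha_0+\beta_0$ is $\sqrt2$ times a unitary. On the other hand, $\alpha_0$ commutes with $z\beta_0$, so
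$$\alpha_0+z\beta_0=2\alpha_0r,\qquad\text{where }r=\tfrac12\big(1+\alpha_0\,(z\beta_0)\big)\text{ is a projection}.$$
Conjugation by $\beta_0$ exchanges $r$ and $1-r$, so $r$ has central trace $1/2$.

Let $\mathcal R$ be the hyperfinite factor of type $\mathrm{II}_\infty$, let $e\in\mathcal R$ be a projection of trace $1$, and let $\vartheta$ be an automorphism of $\mathcal R$ that multiplies the trace by $1/2$. Put $\mathcal M=\mathcal N\,\overline\otimes\,\mathcal R$. The finite projections $1\otimes\vartheta(e)$ and $r\otimes e$ have the same central trace, so they are unitarily equivalent.

The map $2^{1/p}(\mathrm{id}\otimes\vartheta)$ and the left and right multiplications by unitaries are isometries of $L_p(\mathcal M)$. They carry the following vectors to one another:
$$(\alpha_0+\beta_0)\otimes e,\qquad2^{1/2}\,(1\otimes e),\qquad2^{1/2+1/p}\,(r\otimes e),\qquad2^{1/p-1/2}\,(\alpha_0+z\beta_0)\otimes e.$$
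Let $\Lambda$ be the group generated by the image of $\St_4(L)$ and the finitely many isometries just used. Then $\alpha=\alpha_0\otimes e$ and $\beta=\beta_0\otimes e$ define a seed with ratio $\lambda=2^{1/p-1/2}$. For $p>4$ we have $2\lambda^p=2^{2-p/2}<1$.
\end{proof}

The actions constructed above are far from proper, since the infinite subgroup $H$ has a fixed point. By Proposition \ref{prop:steinberg}, this cannot be avoided for groups with a doubling structure.

\begin{question}
Does there exist an infinite group that has property $(TE)$ for every uniformly convex Banach space $E$, and admits a proper affine isometric action on some uniformly convex Banach space?
\end{question}

\end{document}
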